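\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\spinc}{\textnormal{spin}^{c}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\id}{\operatorname{id}}

\title{Exotic involutions and the space of symplectic forms on a 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

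\begin{document}
\maketitle

\begin{abstract}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $b_1=0$ and $b^+\equiv 3 \pmod 4$ that admits an anti-symplectic involution with a fixed point. A smooth surface of degree $4d$ in $\mathbb{CP}^3$ is an example. We prove that the space of symplectic forms isotopic to $\omega$ has nonzero homotopy groups, and nonzero mod $2$ homology, in infinitely many degrees. So the inclusion of the symplectomorphism group in the diffeomorphism group is not a homotopy equivalence, and it does not become one after looping any number of times. No embedded spheres are required. The proof uses a $KO$-valued invariant of families that are twisted by an involution, together with an exotic involution of $S^4$ found by Kang, Park and Taniguchi.
\end{abstract}

\section{Introduction}\label{section: introduction}

Families of Seiberg--Witten equations are one of the few tools for comparing the symplectomorphism group of a closed 4-manifold with its diffeomorphism group. Kronheimer \cite{Kronheimer} introduced the method. Smirnov \cite{Smirnov} and Lin \cite{Lin} used it to find loops of diffeomorphisms that cannot be deformed to loops of symplectomorphisms. In these arguments one counts solutions, and the count sees a single degree, fixed by the dimension of the moduli space.

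This paper describes an obstruction that appears in infinitely many degrees on one manifold. It comes from the real Seiberg--Witten equations, which are associated with an involution. We state the applications first and the gauge-theoretic result (Theorem \ref{thm: congruence}) afterwards.

\subsection{Symplectic forms in high degrees}
Let $(X,\omega)$ be a closed connected symplectic 4-manifold, and let $\Diff(X,[\omega])$ be the group of diffeomorphisms that fix the class $[\omega]$. Consider the inclusion
\begin{equation}\label{eq: inclusion}
i\colon \Symp(X,\omega)\longrightarrow \Diff(X,[\omega]).
\end{equation}

\begin{ques}[{\cite[Question 1.1]{Lin}}]\label{ques: main}
Can $i$ be a homotopy equivalence?
\end{ques}

Write $\Sy_\omega$ for the space of symplectic forms that are joined to $\omega$ by a path of cohomologous symplectic forms. Moser's argument gives a fibration
\begin{equation}\label{eq: Moser}
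\Symp(X,\omega)\cap\Diff_0(X)\longrightarrow \Diff_0(X)\longrightarrow \Sy_\omega .
\end{equation}
Thus $\Sy_\omega$ measures the failure of $i$ to be an equivalence.

Here is what was known. For small rational surfaces, the symplectomorphism groups were determined by Gromov \cite{Gromov} and Abreu--McDuff \cite{AbreuMcDuff}. Seidel \cite{Seidel} showed that squared Dehn twists often lie in the kernel of $i$ on $\pi_0$. For each odd $j$, Kronheimer \cite{Kronheimer} constructed a 4-manifold, depending on $j$, with $\pi_j(\Sy_\omega)\neq0$. Lin \cite{Lin}, extending \cite{Smirnov}, proved that $\pi_1(\Sy_\omega)\neq 0$ whenever $X$ contains a smooth sphere of square $-1$ or $-2$.

More is known for some manifolds with infinite fundamental group. Lin--Wu--Xie--Zhang \cite{LWXZ} found non-isotopic cohomologous forms on irrational ruled surfaces. Lou--Zhang \cite{LouZhang} did the same on $T^4$. They also showed that every homotopy group of $\Diff_\partial(D^4)$ injects into the corresponding group of the space of forms on $T^4$, so Watanabe's classes \cite{Watanabe} survive there. Their proof passes to the universal cover and applies Gromov's theorem on $\R^4$. We know of no earlier result in infinitely many degrees for a simply connected closed 4-manifold with $b^+>1$.

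We call $(X,\omega)$ \emph{real} if it has a smooth involution $\rho$ with $\rho^*\omega=-\omega$ and at least one fixed point.

\begin{introthm}\label{thm: main}
Let $(X,\omega)$ be a closed real symplectic 4-manifold with $b_1(X)=0$ and $b^+(X)\equiv3\pmod 4$.
\begin{enumerate}
\item For every $m\geq1$, we have $\pi_j(\Sy_\omega)\neq0$ for some $j$ with $m\leq j\leq 2m+3$.
\item For every $m\geq1$, we have $H_j(\Sy_\omega;\Z/2)\neq0$ for some $j$ with $m\leq j<2^{m+1}$.
\item There is a diffeomorphism $\delta$ of $X$, supported in a ball, such that either $\delta^*\omega\notin\Sy_\omega$ or $H_1(\Sy_\omega;\Z/2)\neq0$.
\end{enumerate}
\end{introthm}

\begin{introcor}\label{cor: main}
Let $(X,\omega)$ be as in Theorem \ref{thm: main}. Then $i$ fails to induce an isomorphism on $\pi_j$ for infinitely many $j$. The space $\Sy_\omega$ is not homotopy equivalent to any finite-dimensional CW complex. The space of symplectic forms in the class $[\omega]$ is either disconnected or not simply connected.
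\end{introcor}

The hypotheses hold for every smooth projective surface defined over $\R$ that has a real point, $q=0$ and odd $p_g$, with the K\"ahler form of a real projective embedding. Examples are real projective $K3$ surfaces, the elliptic surfaces $E(2n)$, and surfaces of degree $4d$ in $\mathbb{CP}^3$.

\begin{rmk}
Theorem \ref{thm: main} has three limitations. First, it does not decide whether a simply connected closed 4-manifold can carry non-isotopic cohomologous symplectic forms, because we cannot tell which alternative in (3) holds. Second, it does not identify the nonzero degrees within each range, nor whether $i$ fails there to be injective or to be surjective. Third, it answers Question \ref{ques: main} only under the stated hypotheses. For simply connected manifolds with $b^+\equiv1\pmod4$, the integer invariant that we use vanishes.
\end{rmk}

\subsection{Varying the cohomology class, and finite fundamental groups}
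The conclusions usually persist when the cohomology class is allowed to vary. Let $\Sy^{\rm def}_\omega$ be the path component of $\omega$ in the space of all symplectic forms on $X$.

\begin{introthm}\label{thm: deformation}
Let $(X,\omega)$ be as in Theorem \ref{thm: main}. Suppose that $X$ is minimal and that its canonical class is not torsion. Then statements (1)--(3) hold with $\Sy^{\rm def}_\omega$ in place of $\Sy_\omega$.
\end{introthm}

The condition on $b^+$ can also be traded for a condition on $\pi_1$. This covers, for instance, Enriques surfaces with a real point.

\begin{introthm}\label{thm: finite}
Let $(X,\omega)$ be a closed real symplectic 4-manifold whose fundamental group is finite of even order. Then each of $\pi_j(\Sy_\omega)$ and $H_j(\Sy_\omega;\Z/2)$ is nonzero for infinitely many $j$.
\end{introthm}

\subsection{Statement of the congruence}
Let $\iota$ be an orientation-preserving involution of $X$ whose fixed set contains a surface. Let $\s$ be a $\spinc$ structure with $\iota^*\s\cong\bar\s$. Put
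\[
k(\s)=\frac{c_1(\s)^2-\operatorname{sign}(X)}{8},
\]
and let $b^+_-(\iota)$ be the positive index of the intersection form on the $(-1)$-eigenspace of $\iota^*$. When $b_1(X)=0$ and $k(\s)=b^+_-(\iota)$, the real Seiberg--Witten map has a degree $\deg(X,\iota,\s)\in\Z$, defined up to sign \cite{Miyazawa,Baraglia}.

Let $Z$ be a finite connected CW complex with a free cellular involution $z\mapsto\bar z$, and denote the quotient by $Z/C_2$. Let $\sigma$ be the real line bundle on $Z/C_2$ associated with this double cover, and put $\lambda=[\sigma]-1\in KO(Z/C_2)$.

\begin{introthm}\label{thm: congruence}
Suppose that $b_1(X)=0$, that $b^+(X)=2k-1$ with $k$ even, and that $k(\s)=b^+_-(\iota)=k$. Let $\{\omega_z\}_{z\in Z}$ be a continuous family of symplectic forms with canonical $\spinc$ structure $\s$ such that
\[
\omega_{\bar z}=-\iota^*\omega_z .
\]
Suppose there is a class $v\in H^2(X;\R)$ with $\iota^*v=-v$, $v\cdot v\geq0$, and $v\cdot[\omega_z]>0$ for all $z$. Then $\deg(X,\iota,\s)=\pm2d$ for an integer $d\equiv1\pmod4$, and
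\[
\frac{d-1}{2}\cdot\lambda=0\quad\text{in }KO(Z/C_2).
\]
\end{introthm}

If $\iota$ is itself anti-symplectic, then $d=1$. Theorem \ref{thm: congruence} says that when $\iota$ is anti-symplectic only up to homotopies of sufficiently high order, $d$ must be $2$-adically close to $1$.

To deduce Theorem \ref{thm: main}, we insert $2^m$ copies of an exotic involution of the 4-ball into $\rho$. The new involution $\rho_m$ has $d=(-3)^{2^m}$. An elementary doubling argument produces a family as above over $Z=S^m$, while Theorem \ref{thm: congruence} forbids one over $S^{2m+4}$. The space $\Sy_\omega$ does not depend on $m$, and its topology has to account for the gap.

\begin{rmk}
The real Seiberg--Witten invariants go back to Tian--Wang \cite{TianWang}. The degree, and its use to detect exotic involutions, are due to Miyazawa \cite{Miyazawa}. Baraglia \cite{Baraglia} proved the connected sum formula that we use, and applied it to build exotic involutions from real symplectic manifolds with $b^+-b_1\equiv3\pmod 4$.

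The closest earlier work is that of Kang, Park and Taniguchi \cite{KPT}. They found the involution of the standard $S^4$ on which our applications depend (Theorem \ref{thm: KPT}), and they showed that its degree modulo $8$ detects an exotic mapping class. They also proved that the space of positive scalar curvature metrics on $S^4$ has nonzero homotopy groups in infinitely many degrees. The idea that the real degree controls a non-equivariant family invariant is theirs, and Theorem \ref{thm: main}(1) is a symplectic counterpart of their result on metrics. Their invariant relies on $\mathrm{Pin}(2)$ symmetry and is applied to families with no irreducible solutions. Neither feature is available for a symplectic family, since Taubes's perturbation breaks the symmetry and always leaves one solution. Theorem \ref{thm: congruence} is designed for that situation.
\end{rmk}

\subsection{Organization of the paper}
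Section \ref{section: recollection} recalls the real degree and the results of Taubes that we need. Section \ref{section: KO} constructs the $KO$-valued invariant and proves Theorem \ref{thm: congruence}. Section \ref{section: involutions} builds the involutions $\rho_m$ and the families over $S^m$. The remaining results are proved in Section \ref{section: proofs}. A reader who accepts Theorem \ref{thm: congruence} can skip Section \ref{section: KO}.

\section{Recollection of real Seiberg--Witten theory}\label{section: recollection}

In this section and the next, $X$ is a closed connected oriented 4-manifold with $b_1(X)=0$. The pair $\iota,\s$ is as in the introduction, and $k=k(\s)$.

\subsection{Equivariant families and their approximations}
Under these assumptions $\iota$ lifts to an antilinear involution $J$ of the spinor bundles $S^\pm$ that is compatible with Clifford multiplication. This lift is unique up to isomorphism \cite[\S2]{Baraglia}. We let $J$ act on imaginary-valued forms by $-\iota^*$. Together with the constant gauge transformations, it generates the group
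\[
O(2)=S^1\rtimes C_2,\qquad C_2=\langle J\rangle .
\]
We write $\sigma$ for the sign representation of $C_2$, and $\C$ for the standard representation of $O(2)$. The space $H^+$ of imaginary self-dual harmonic forms for an invariant metric is a representation of $C_2$, and its fixed part has dimension $b^+_-(\iota)$.

For a metric $g$ and a self-dual 2-form $\eta$, the Seiberg--Witten equations are
\begin{equation}\label{eq: SW}
D_A\phi=0,\qquad F_A^+=q(\phi)+i\eta ,
\end{equation}
where $A$ is a connection on $\det S^+$. Any two metrics are related by a unique positive symmetric isometry of $TX$. We use it to identify their spinor bundles and their bundles of self-dual forms. These identifications commute with $J$.

\begin{defi}
Let $B$ be a compact space with an involution $b\mapsto\bar b$. An \emph{equivariant family} over $B$ is a continuous family of pairs $(g_b,\eta_b)$ with $g_{\bar b}=\iota^*g_b$ and $\eta_{\bar b}=-\iota^*\eta_b$.
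\end{defi}

We only need the cases where $B$ is a point or the cone on $Z$. In both cases $B$ contracts equivariantly to a fixed point $o$. The next proposition is the usual finite-dimensional approximation of Bauer and Furuta \cite{BauerFuruta}. See \cite{BaragliaKonno} for families and \cite[\S4]{Baraglia} for the $O(2)$ symmetry. We recall the construction in order to explain (b).

\begin{pro}\label{pro: approximation}
Given an equivariant family over $B$, there are orthogonal representations of $O(2)$,
\[
V=\C^{a+k}\oplus V_0,\qquad W=\C^a\oplus W_0,\qquad W_0\cong V_0\oplus H^+,
\]
with $S^1$ acting trivially on $V_0$ and $W_0$. There is also a continuous family of smooth $S^1$-equivariant maps $f_b\colon D(V)\to W$, defined on a closed ball and nonzero on its boundary, with $f_{\bar b}\circ J=J\circ f_b$. They can be chosen with the following properties.
\begin{enumerate}
\item[(a)] If \eqref{eq: SW} has no reducible solution for any $b$, then no $f_b$ has a zero in $V_0$.
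\item[(b)] Let $B_0\subset B$ be closed. Suppose that for every $b\in B_0$ the moduli space of \eqref{eq: SW} is a single irreducible regular point. Then for every $b\in B_0$ the set $f_b^{-1}(0)$ is a single free $S^1$-orbit, cut out transversely.
\end{enumerate}
\end{pro}

\begin{proof}
Fix a $J$-invariant reference connection and add the Coulomb gauge condition to \eqref{eq: SW}. This gives maps
\[
\mu_b=l_b+c_b\colon L^2_4(i\Lambda^1\oplus S^+)\longrightarrow L^2_3(i\Lambda^0)/i\R\ \oplus\ L^2_3(i\Lambda^+\oplus S^-).
\]
Here $l_b$ is linear and Fredholm, with index $\C^k-H^+$, and $c_b$ is the sum of a constant and a compact quadratic map. The moduli space is $\mu_b^{-1}(0)/S^1$. All zeros of all the $\mu_b$ lie in the interior of one ball.

Choose an increasing sequence of finite-dimensional $O(2)$-invariant subspaces $W_j$ of the target with dense union, and let $p_j$ be the orthogonal projections. For large $j$, the space $W_j$ is transverse to every $l_b$. The spaces $l_b^{-1}(W_j)$ then form an equivariant vector bundle over $B$, which is a product $B\times V$ because $B$ is equivariantly contractible. Put $W=W_j$, and let $f_b$ be the restriction of $\mu_{b,j}=l_b+p_jc_b$ to the ball in $V$.

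The maps $f_b$ and $\mu_{b,j}$ have the same zeros in the ball. A zero is transverse for one exactly when it is transverse for the other, since $l_b$ induces an isomorphism between the quotients by $V$ and by $W$. By compactness of $c_b$, we have $\mu_{b,j}\to\mu_b$ in $C^1$ on the ball, uniformly in $b$. Since $l_b$ is Fredholm, any sequence of zeros of the $\mu_{b_j,j}$ in the ball has a subsequence converging to a zero of some $\mu_b$.

For large $j$, this rules out zeros on the boundary and gives (a). It also shows that for $b\in B_0$ all zeros of $f_b$ lie near the unique orbit of zeros of $\mu_b$. The implicit function theorem, applied on a slice to that orbit, gives (b).
\end{proof}

\subsection{The real degree}
Suppose that $k=b^+_-(\iota)$. Then the fixed subspaces $V^J$ and $W^J$ have the same dimension, and $\deg(X,\iota,\s)$ is by definition the degree of
\[
f_o^J\colon \bigl(D(V^J),\partial D(V^J)\bigr)\longrightarrow \bigl(W^J,W^J\setminus\{0\}\bigr).
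\]
Up to sign, it is independent of the metric, the perturbation and the approximation. We use two results about it.

\begin{thm}[Baraglia {\cite[\S1.2(7)]{Baraglia}}]\label{thm: sum}
Let $(X_1,\iota_1,\s_1)$ and $(X_2,\iota_2,\s_2)$ be as above, with $b_1(X_j)=0$ and $k(\s_j)=b^+_-(\iota_j)$. Form the equivariant connected sum at non-isolated fixed points. Then
\[
\deg(X_1\#X_2,\iota_1\#\iota_2,\s_1\#\s_2)=\pm\deg(X_1,\iota_1,\s_1)\cdot\deg(X_2,\iota_2,\s_2).
\]
\end{thm}

\begin{thm}[Kang--Park--Taniguchi \cite{KPT}]\label{thm: KPT}
The standard smooth $S^4$ has an orientation-preserving involution $\tau$, with fixed set a 2-sphere, such that $|\deg(S^4,\tau,\s_0)|=3$. Here $\s_0$ is the unique $\spinc$ structure.
\end{thm}

The involution $\tau$ is the deck transformation of the double cover branched along a Cappell--Shaneson 2-knot. That cover is diffeomorphic to $S^4$ by work of Akbulut and Gompf.

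\subsection{Symplectic 4-manifolds}
Let $\omega$ be a symplectic form with canonical class $K$, and let $g$ be a compatible metric. The anticanonical bundle carries a canonical connection $A_\omega$. Put $\gamma_\omega=-iF_{A_\omega}$. This is a closed real 2-form in the class $2\pi K$. It is natural under diffeomorphisms. It changes sign when $(\omega,g)$ is replaced by $(-\omega,g)$, because the anticanonical bundle and its connection are then conjugated.

\begin{thm}[Taubes \cite{Taubes94,Taubes95}; see also \cite{HutchingsTaubes}]\label{thm: Taubes}
Consider \eqref{eq: SW} for the canonical $\spinc$ structure, with $\eta=\gamma_\omega^+-r\omega$. There is a number $r_0$ such that for all $r\geq r_0$ the moduli space is a single irreducible regular point.
\end{thm}

The estimates in the proof involve only bounds on the curvature and the Nijenhuis tensor. So one $r_0$ works for any compact family of pairs $(\omega,g)$.

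\begin{lem}\label{lem: real symplectic}
Let $(X,\omega)$ be real, with involution $\rho$ and canonical $\spinc$ structure $\s$. Suppose that $b_1(X)=0$ and $b^+(X)=2k-1$ with $k$ even. Then $k(\s)=b^+_-(\rho)=k$ and $\deg(X,\rho,\s)=\pm2$.
\end{lem}

\begin{proof}
This is essentially contained in \cite{Baraglia}. The fixed set of $\rho$ is a Lagrangian surface, and $\rho^*\s\cong\bar\s$. The identity $K^2=2\chi(X)+3\operatorname{sign}(X)$ gives $k(\s)=k$.

Choose a $\rho$-invariant compatible metric and Taubes's perturbation. These form an equivariant family over a point. By Proposition \ref{pro: approximation}(b), the zero set of $f_o$ is one circle, cut out transversely. The involution $J$ acts on this circle by a reflection. So $f_o^J$ has exactly two zeros, which are exchanged by $-1\in S^1$, and its derivative at each of them is invertible. In particular $\dim V^J=\dim W^J$, which says that $k=b^+_-(\rho)$. The element $-1$ has determinant $(-1)^{a+k}$ on $V^J$ and $(-1)^a$ on $W^J$. As $k$ is even, the two zeros have the same sign.
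\end{proof}

\section{A $KO$-valued invariant of equivariant families}\label{section: KO}

Throughout this section we assume that $b^+(X)=2k-1$, that $k(\s)=b^+_-(\iota)=k$, and that $k$ is even. We fix an equivariant family over $B$ with no reducible solutions, and an approximation as in Proposition \ref{pro: approximation}.

\subsection{Definition of the invariant}
Consider the $C_2$-manifold
\[
N=\bigl(\operatorname{int}D(V)\setminus V_0\bigr)/S^1 .
\]
The representations $\C$ and $W$ determine equivariant real vector bundles $L$ and $\W$ on $N$. The maps $f_b$ descend to sections $s_b$ of $\W$. By Proposition \ref{pro: approximation}(a), their zeros form a compact subset of $B\times N$.

Put $L_0=\R\oplus\sigma$. Since $J$ acts on the Lie algebra of $S^1$ by $-1$, and since $H^+\oplus\sigma\cong kL_0$ by our assumptions, we have equivariant isomorphisms
\begin{equation}\label{eq: bundles}
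TN\oplus\sigma\cong(a+k)L\oplus V_0,\qquad \W\cong aL\oplus W_0,\qquad W_0\oplus\sigma\cong V_0\oplus kL_0 .
\end{equation}
At a fixed point $x\in N^J$, the fiber $L_x$ is isomorphic to $L_0$. Hence
\begin{equation}\label{eq: same rep}
T_xN\cong\W_x\quad\text{as representations of }C_2 .
\end{equation}

Embed $N$ equivariantly in a representation $U$ that is a sum of eight copies of some real representation. Let $\nu$ be the normal bundle, which we identify with a tubular neighborhood of $N$ in $U$. By an \emph{equivariant spin structure} on a bundle we mean a spin structure together with a lift of the $C_2$-action.

\begin{lem}\label{lem: spin}
The representation $U$ and the bundle $\nu\oplus\W$ have the same rank, and both admit equivariant spin structures.
\end{lem}

\begin{proof}
From \eqref{eq: bundles} we get
\[
(\nu\oplus\W)\oplus kL\oplus V_0\cong U\oplus kL_0\oplus V_0 ,
\]
so the ranks agree. Adding $kL_0\oplus3V_0$ to both sides gives
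\[
(\nu\oplus\W)\oplus k(L\oplus L_0)\oplus4V_0\cong U\oplus 2kL_0\oplus4V_0 .
\]
Four copies of a real representation form a quaternionic representation, which is equivariantly spin. This applies to $U$, $2kL_0$ and $4V_0$.

The plane bundle $L$ is oriented and $J$ reverses its orientation. So $\det_\R L\cong\sigma\cong\det_\R L_0$. It follows that $2(L\oplus L_0)=(L\oplus L_0)\otimes\C$ has trivial equivariant complex determinant, and is therefore equivariantly spin. As $k$ is even, the same holds for $k(L\oplus L_0)$. If a direct sum and one of its two summands are equivariantly spin, then so is the other summand. The lemma follows.
\end{proof}

Fix these spin structures. The common rank is divisible by $8$, so $U$ and $\nu\oplus\W$ have Thom classes in $KO_{C_2}$ \cite{ABS,Atiyah}. Consider the equivariant map
\[
t\colon B\times\nu\longrightarrow\nu\oplus\W,\qquad t(b,y)=(y,s_b(x))\quad\text{for }y\in\nu_x .
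\]
The preimage of the zero section is compact. So the Thom class pulls back to a compactly supported class on $B\times\nu$, which we extend by zero to $B\times U$.

\begin{defi}
The invariant $\Phi\in KO_{C_2}(B)$ is the class that corresponds to this pull-back under the Thom isomorphism for $U$.
\end{defi}

Since $B$ is equivariantly contractible, we may regard $\Phi$ as an element of $RO(C_2)=\Z\oplus\Z\sigma$. Its restriction to a closed invariant subset of $B$ can be computed from the sections over that subset alone. It is unchanged by equivariant deformations of the sections that keep the zero set compact. It is also additive over isolated pieces of the zero set.

\subsection{Two computations}
We compute $\Phi$ first on $Z$ and then at the vertex of the cone.

\begin{lem}\label{lem: one zero}
Let $B_0\subset B$ be closed, invariant and connected. Suppose that for every $b\in B_0$ the section $s_b$ has exactly one zero, and that this zero is transverse. Then $\Phi|_{B_0}=\pm[\ell]$ for an equivariant real line bundle $\ell$ on $B_0$.
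\end{lem}

\begin{proof}
The zeros define a continuous equivariant map $x\colon B_0\to N$. Near its graph, we can deform $t$ to its fiberwise derivative. This derivative is an equivariant isomorphism
\[
B_0\times U=x^*(\nu\oplus TN)\longrightarrow x^*(\nu\oplus\W),
\]
and we can deform it further to an isometry. Thus $\Phi|_{B_0}$ is the ratio of the Thom classes of two equivariant spin structures on $B_0\times U$, whose orientations may be opposite. Reversing the orientation exchanges the two half-spinor bundles, which changes the sign of the Thom class. Two equivariant spin structures with the same orientation differ by an equivariant real line bundle, and their Thom classes differ by multiplication by that bundle.
\end{proof}

\begin{lem}\label{lem: character}
The character of $\Phi\in RO(C_2)$ takes the value $\pm\frac12\deg(X,\iota,\s)$ at $J$.
\end{lem}

\begin{proof}
We work with $s=s_o$, and first make it transverse by a compactly supported equivariant perturbation. Begin by making the section $s^J$ of $\W^J\to N^J$ transverse, so that it has finitely many zeros. At each of them, the derivative of $s$ normal to $N^J$ is a linear map between the $(-1)$-eigenspaces of $T_xN$ and $\W_x$. These have equal dimension by \eqref{eq: same rep}. So we can make this map invertible by a small equivariant perturbation that vanishes on $N^J$. The remaining zeros lie in a compact subset of the free part of $N$, where ordinary transversality applies on the quotient.

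Now $\Phi$ is a sum of contributions from the orbits of zeros. A free orbit contributes a multiple of the regular representation, whose character vanishes at $J$. A fixed zero $x$, with derivative $A\colon T_xN\to\W_x$, contributes an element $\varphi(x,A)\in\{\pm1,\pm\sigma\}$ by the proof of Lemma \ref{lem: one zero}. This element is defined for every $x\in N^J$ and every equivariant isomorphism $A$, and it is locally constant in $(x,A)$.

Composing $A$ with the reflection of a trivial summand multiplies $\varphi$ by $-1$. Composing it with the reflection of a summand $\sigma$ multiplies $\varphi$ by $-\sigma$. Indeed, the map $-1$ on $\sigma$ has degree $-1$, and it has degree $1$ on the fixed set. Its equivariant degree is therefore $1-[C_2]$ in the Burnside ring, and this element maps to $-\sigma$ in $RO(C_2)$.

The character of $-\sigma$ at $J$ is $+1$. So the value of the character of $\varphi(x,A)$ at $J$ depends only on $x$ and on the orientation class of $A^J\colon T_xN^J\to\W_x^J$, and it changes sign with that class. These values therefore define an orientation of $\det TN^J\otimes\det\W^J$. The value of the character of $\Phi$ at $J$ is the number of zeros of $s^J$, counted with this orientation.

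Every $S^1$-orbit in $V\setminus V_0$ that is preserved by $J$ contains exactly two fixed points. Hence
\[
N^J=\bigl(\operatorname{int}D(V^J)\setminus V_0\bigr)/\{\pm1\}.
\]
This manifold is connected, so the orientation above is unique up to an overall sign. Since $k$ is even, orientations of $V^J$ and $W^J$ also induce such an orientation. For that one, the signed number of zeros of $s^J$ is half the degree of $f_o^J$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: congruence}}
Let $B$ be the cone on $Z$, and write its points as $uz$ with $u\in[0,1]$ and $z\in Z$. We first construct an equivariant family over $B$ with no reducible solutions.

Fix an $\iota$-invariant metric $g_o$. Polar decomposition of $\omega_z$ with respect to $g_o$ gives a compatible metric $g_z$, and $g_{\bar z}=\iota^*g_z$. Put $g_{uz}=(1-u)g_o+ug_z$. Let $\beta$ be a closed form that represents $v$ and satisfies $\iota^*\beta=-\beta$. Define closed forms
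\[
\xi_{uz}=u\,(\gamma_{\omega_z}-r\omega_z)-(1-u)\,r\beta ,
\]
and let $\eta_{uz}$ be the self-dual part of $\xi_{uz}$ for the metric $g_{uz}$. This is an equivariant family, and over $Z$ it is Taubes's perturbation.

There is a reducible solution at $uz$ exactly when the self-dual harmonic part of the class
\[
[\xi_{uz}]-2\pi K=-2\pi(1-u)K-r\bigl((1-u)v+u[\omega_z]\bigr)
\]
vanishes. The class $(1-u)v+u[\omega_z]$ has positive square for $u>0$. For $u=0$ it is nonzero and has nonnegative square. So its self-dual part is nonzero for every metric. By compactness of $B$, there are no reducible solutions once $r$ is large. We also take $r$ large enough for Theorem \ref{thm: Taubes} to apply to every $\omega_z$.

By Theorem \ref{thm: Taubes}, Proposition \ref{pro: approximation}(b) and Lemma \ref{lem: one zero}, the image of $\Phi$ in $KO_{C_2}(Z)=KO(Z/C_2)$ is $\pm[\ell]$ for a real line bundle $\ell$. Change the sign of $\Phi$ so that this image is $[\ell]$. Then $\Phi$ has rank one, so $\Phi=1+n(\sigma-1)$ for an integer $n$, and
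\[
1+n\lambda=[\ell]\quad\text{in }KO(Z/C_2).
\]
Taking $w_1$ of both sides shows that $\ell\cong\sigma^{\otimes n}$. By Lemma \ref{lem: character}, we have $\deg(X,\iota,\s)=\pm2(1-2n)$.

If $n$ is even, then $n\lambda=0$, and we take $d=1-2n$. If $n$ is odd, then $(n-1)\lambda=0$, and we take $d=2n-1$. In both cases $d\equiv1\pmod4$ and $\frac{d-1}2\lambda=0$. \qed

\section{Involutions that are anti-symplectic up to homotopy}\label{section: involutions}

\subsection{Doubling an involution of the ball}
Let $c=\operatorname{diag}(1,1,-1,-1)$ act on $\R^4$. Let $\D$ be the group of diffeomorphisms of $\R^4$ that are the identity outside the unit ball, with the $C^\infty$ topology. Conjugation by $c$ is an automorphism $\kappa$ of $\D$. Since $c\in SO(4)$, the automorphism $\kappa$ is homotopic to the identity through automorphisms.

Choose a fixed point $q$ of the involution $\tau$ of Theorem \ref{thm: KPT}, and a chart around $q$ in which $\tau$ equals $c$. By the disk theorem, there is a diffeomorphism $S^4\setminus\{q\}\to\R^4$ that agrees near $q$ with this chart followed by $x\mapsto x/|x|^2$. We can make it orientation-preserving by first composing the chart with a reflection that commutes with $c$. After rescaling, $\tau$ becomes an involution $\tau_0$ of $\R^4$ that equals $c$ outside the unit ball.

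Let $\alpha_\pm\colon\D\to\D$ be conjugation by the similarities $x\mapsto(x\pm e_1)/2$. These homomorphisms commute with $\kappa$, their images commute with each other, and each is homotopic to the identity through homomorphisms. Define involutions $\tau_m$ inductively by
\[
\tau_{m+1}=c\circ\alpha_+(c\tau_m)\circ\alpha_-(c\tau_m).
\]
Thus $\tau_m$ is obtained from $c$ by inserting $2^m$ small copies of $\tau_0$ along the fixed plane. We give $S^m$ the antipodal involution and a base point $z_0\in S^0\subset S^m$.

\begin{pro}\label{pro: doubling}
For every $m\geq0$ there is a continuous map $h\colon S^m\to\D$ with $h(z_0)=\id$ and
\begin{equation}\label{eq: equivariance}
h(-z)=c\circ h(z)\circ\tau_m=\kappa(h(z))\circ(c\tau_m)\qquad\text{for all }z\in S^m .
\end{equation}
\end{pro}

\begin{proof}
Note that $g\mapsto c\circ g\circ\tau_m$ is an involution of the space $\D$, so \eqref{eq: equivariance} is an equivariance condition. For $m=0$, take $h(z_0)=\id$ and $h(-z_0)=c\tau_0$.

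Given $h$ on $S^m$, put $H=\alpha_+(h)\,\alpha_-(h)$. This map satisfies \eqref{eq: equivariance} with $\tau_{m+1}$ in place of $\tau_m$. It is enough to make $H$ null-homotopic while keeping this condition and its value at $z_0$. We can then extend it over the upper hemisphere of $S^{m+1}$, and over the lower hemisphere by equivariance.

Suppose first that $m=0$, and put $\delta=c\tau_0$. Then $\delta\circ\kappa(\delta)=\id$, so $[\delta]^2=1$ in $\pi_0(\D)$. Hence $H(-z_0)=\alpha_+(\delta)\alpha_-(\delta)$ lies in the identity component, as required.

Now let $m\geq1$. Addition in $\pi_m(\D)$ is given by pointwise multiplication, so $[H]=2[h]$. The map $\kappa$ is homotopic to the identity. The element $c\tau_m=h(-z_0)$ lies in the identity component. The group $\pi_1(\D)$ acts trivially on $\pi_m(\D)$. So \eqref{eq: equivariance} implies
\[
(-1)^{m+1}[h]=[h].
\]
If $m$ is even, this gives $[H]=0$.

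If $m$ is odd, choose a map $y\colon S^m\to\D$ in the class $-[h]$ that is the identity outside a small disk in the open upper hemisphere. Replace $H$ by
\[
H'(z)=y(z)\,\kappa(y(-z))\,H(z).
\]
For each $z$, at least one of $y(z)$ and $y(-z)$ is the identity. It follows that $H'$ satisfies the same equivariance condition as $H$. Moreover $H'(z_0)=\id$, because $z_0$ lies on the equator. The antipodal map has degree one, so $[H']=-[h]-[h]+2[h]=0$.
\end{proof}

\subsection{The involutions $\rho_m$}
Let $(X,\omega)$ be real, with involution $\rho$. Choose an oriented chart $\R^4\subset X$, centered at a fixed point $p$, in which $\rho$ equals $c$. We extend elements of $\D$ by the identity to diffeomorphisms of $X$. Let $\rho_m$ be the involution that equals $\tau_m$ in the chart and $\rho$ elsewhere. Then
\begin{equation}\label{eq: rho m}
(X,\rho_m)\cong(X,\rho)\,\#\,2^m(S^4,\tau).
\end{equation}
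The involutions $\rho_m$ and $\rho$ differ by a diffeomorphism supported in a ball. They therefore act in the same way on cohomology and on $\spinc$ structures. In particular,
\[
T_m(\omega')=-\rho_m^*\omega'
\]
defines an involution of the space of all symplectic forms on $X$, and it preserves the subspace of forms in the class $[\omega]$.

\begin{pro}\label{pro: sphere family}
For $m\geq1$, the involution $T_m$ preserves $\Sy_\omega$ and $\Sy_\omega^{\rm def}$, and there is an equivariant map $S^m\to(\Sy_\omega,T_m)$. For $m=0$, we have $T_0(\omega)=\delta^*\omega$, where $\delta=c\tau_0\in\D$.
\end{pro}

\begin{proof}
Take $h$ as in Proposition \ref{pro: doubling}, and put $\omega_z=h(z)^*\omega$. These forms are cohomologous to $\omega$, and $\omega_{z_0}=\omega$. On $X$, equation \eqref{eq: equivariance} reads $h(-z)=\rho\circ h(z)\circ\rho_m$. Hence
\[
\omega_{-z}=\rho_m^*\,h(z)^*\rho^*\omega=-\rho_m^*\omega_z .
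\]
For $m=0$, this is the last assertion. For $m\geq1$, the sphere is connected, so all the $\omega_z$ lie in $\Sy_\omega$. In particular $T_m(\omega)\in\Sy_\omega$, and so $T_m$ preserves both path components.
\end{proof}

\section{Homotopy and homology of the space of symplectic forms}\label{section: proofs}

All the applications follow from one topological lemma.

\begin{lem}\label{lem: topology}
Let $S$ be a path-connected space with an involution, and let $1\leq m\leq n$. Assume the following.
\begin{enumerate}
\item[(i)] There is an equivariant map $S^m\to S$.
\item[(ii)] If $Z$ is a finite connected complex with a free cellular involution and an equivariant map $Z\to S$, then $2^{n}\lambda=0$ in $KO(Z/C_2)$.
\end{enumerate}
Then $\pi_j(S)\neq0$ for some $j$ with $m\leq j\leq2n+1$, and $H_j(S;\Z/2)\neq0$ for some $j$ with $m\leq j<2^n$.
\end{lem}

\begin{proof}
An equivariant map $S^j\to S$ extends equivariantly to $S^{j+1}$ if $\pi_j(S)=0$. So if $\pi_j(S)=0$ for $m\leq j\leq2n+1$, there is an equivariant map $S^{2n+2}\to S$. By Adams \cite{Adams}, the order of $\lambda\in KO(\mathbb{RP}^N)$ is $2^{\varphi(N)}$, where $\varphi(N)$ is the number of integers in $[1,N]$ that are congruent to $0$, $1$, $2$ or $4$ modulo $8$. Since $\varphi(2n+2)\geq n+1$, this contradicts (ii).

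For the second statement we use coefficients in $\Z/2$. Let $Y=(S\times S^\infty)/C_2$, and let $w\in H^1(Y)$ be the class of the double cover. By (i), there is a map $\mathbb{RP}^m\to Y$ that pulls $w$ back to the generator. Hence $w^m\neq0$.

We claim that $w^{2^n}=0$. Since the coefficients form a field, it suffices to check this after pulling back to an arbitrary finite connected complex that maps to $Y$. Let $Z$ be the induced double cover of that complex. If $Z$ is disconnected, then $w$ pulls back to zero. Otherwise (ii) applies. The total Stiefel--Whitney class of $2^n\lambda$ is $(1+w)^{2^n}=1+w^{2^n}$, so the claim follows.

Thus there is a $j$ with $m\leq j<2^n$ such that $w^j\neq0$ and $w^{j+1}=0$. The Gysin sequence of the double cover contains the exact segment
\[
H^j(S)\longrightarrow H^j(Y)\xrightarrow{\ \cup\, w\ }H^{j+1}(Y).
\]
Hence $H^j(S)\neq0$, and so $H_j(S)\neq0$.
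\end{proof}

We also need an arithmetic remark. Write a positive integer $M$ as $2^e$ times an odd number. Then $(-3)^M\equiv1\pmod 4$, and $((-3)^M-1)/2$ is an odd multiple of $2^{e+1}$. On a finite connected complex, $\lambda$ is nilpotent and satisfies $\lambda^2=-2\lambda$, so its order is a power of $2$. Therefore
\begin{equation}\label{eq: valuation}
\frac{(-3)^M-1}{2}\cdot\lambda=0\quad\Longrightarrow\quad 2^{e+1}\lambda=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\s$ be the canonical $\spinc$ structure of $\omega$. It is also the canonical $\spinc$ structure of every form in $\Sy_\omega$. Write $b^+(X)=2k-1$. By Lemma \ref{lem: real symplectic}, we have $k(\s)=b^+_-(\rho_m)=k$. That lemma, together with \eqref{eq: rho m} and Theorems \ref{thm: sum} and \ref{thm: KPT}, also gives
\[
\deg(X,\rho_m,\s)=\pm2\cdot3^{2^m}.
\]
Suppose that $T_m$ preserves $\Sy_\omega$, and let $Z\to(\Sy_\omega,T_m)$ be an equivariant map as in Lemma \ref{lem: topology}(ii). Theorem \ref{thm: congruence} applies with $\iota=\rho_m$ and $v=[\omega]$, and the integer $d$ there is $(-3)^{2^m}$. By \eqref{eq: valuation}, we get $2^{m+1}\lambda=0$. So condition (ii) of Lemma \ref{lem: topology} holds with $n=m+1$.

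For $m\geq1$, Proposition \ref{pro: sphere family} shows that $T_m$ preserves $\Sy_\omega$ and supplies condition (i). Lemma \ref{lem: topology} then gives statements (1) and (2).

For (3), take $\delta=c\tau_0$ and suppose that $\delta^*\omega\in\Sy_\omega$. Then $T_0$ preserves $\Sy_\omega$, so condition (ii) holds with $n=1$. A path from $\omega$ to $T_0(\omega)$, followed by its image under $T_0$, is an equivariant map $S^1\to\Sy_\omega$. Lemma \ref{lem: topology}, with both of its parameters equal to $1$, gives $H_1(\Sy_\omega;\Z/2)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
Suppose that $i$ induces an isomorphism on $\pi_j$ for all large $j$. The long exact sequence of \eqref{eq: Moser} then gives $\pi_j(\Sy_\omega)=0$ for all large $j$, which contradicts Theorem \ref{thm: main}(1). The other two assertions follow from parts (2) and (3) of that theorem.
\end{proof}

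\begin{proof}[Proof of Theorem \ref{thm: deformation}]
Every form $\omega'\in\Sy_\omega^{\rm def}$ has canonical $\spinc$ structure $\s$ and canonical class $K$. Since $b^+(X)>1$ and $K$ is not torsion, Taubes's theorems give $K\cdot[\omega']>0$. Since $X$ is minimal, they also give $K\cdot K\geq0$ \cite{Taubes95,Taubes96}. Moreover $\rho_m^*K=-K$. So Theorem \ref{thm: congruence} applies to families in $\Sy_\omega^{\rm def}$ with $v=K$. The proof of Theorem \ref{thm: main} now goes through unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: finite}]
Let $(\widehat X,\widehat\omega)$ be the universal cover. The integer $(\chi+\operatorname{sign})/4$ is multiplicative in finite covers, and it equals $(1+b^+)/2$ when $b_1=0$. Hence $b^+(\widehat X)\equiv3\pmod4$.

Let $\widehat\rho$ be the lift of $\rho$ that fixes a chosen preimage of $p$. Its square is a deck transformation with a fixed point, so $\widehat\rho$ is an anti-symplectic involution. Let $M_0\geq1$ be the number of preimages of $p$ that it fixes, and write $M_0$ as $2^e$ times an odd number.

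The involution $\rho_m$ lifts to an involution $\widehat\rho_m$ that agrees with $\widehat\rho$ outside the preimages of the unit ball of our chart. On each of the $M_0$ invariant balls, it is a copy of $\tau_m$. The other balls are exchanged in pairs. On such a pair, $\widehat\rho_m$ is conjugate to $\widehat\rho$ by a diffeomorphism supported in one of the two balls. Therefore
\[
(\widehat X,\widehat\rho_m)\cong(\widehat X,\widehat\rho)\,\#\,2^mM_0\,(S^4,\tau),
\]
by a diffeomorphism that preserves cohomology classes and $\spinc$ structures. As before, the degree of $\widehat\rho_m$ for the canonical $\spinc$ structure is $\pm2\cdot3^{2^mM_0}$.

Let $m\geq1$. An equivariant family $Z\to(\Sy_\omega,T_m)$ pulls back to a family on $\widehat X$, and Theorem \ref{thm: congruence} applies to it with $\iota=\widehat\rho_m$ and $v=[\widehat\omega]$. By \eqref{eq: valuation}, condition (ii) of Lemma \ref{lem: topology} holds for $\Sy_\omega$ with $n=m+e+1$. Condition (i) holds by Proposition \ref{pro: sphere family}. So $\Sy_\omega$ has a nonzero homotopy group and a nonzero mod $2$ homology group in degrees at least $m$. Since $m$ is arbitrary, the theorem follows.
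\end{proof}

\end{document}
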